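\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\R}{\mathscr{R}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sect}{\operatorname{Sect}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\Vert #1\Vert}

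\begin{document}

\title[The Kato problem on Cartan--Hadamard manifolds]{The Kato square root problem on Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kato's square root problem has a negative answer on complete Riemannian manifolds. In every dimension $n\geq 2$ we construct a Cartan--Hadamard manifold and an operator $L=-\dive A\nabla$, with $A$ real, smooth and as close to the identity as we please, such that neither of the spaces $\Dom(\sqrt L)$ and $W^{1,2}$ contains the other. The curvature may be taken to grow arbitrarily slowly, and the homogeneous estimate fails even under bounded geometry. Next, we answer the self-adjoint form of Kato's question in the negative for Laplace--Beltrami operators. Along an analytic family of uniformly equivalent complete metrics, the square root of the Laplacian and the $L^2$ Riesz transform can be discontinuous in operator norm.
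\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to decide whether the solution of Kato's square root problem extends from the Euclidean space to all complete Riemannian manifolds. We prove that it does not; the statements are collected in Section~\ref{s: main}. The problem has two forms, one about the domain of the square root and one about its dependence on a parameter. Both fail on simply connected surfaces of nonpositive curvature.

\smallskip
Let us first recall the Euclidean picture. Let $A$ be a bounded, measurable and uniformly accretive matrix field on $\rr^n$, and set $L=-\dive A\nabla$. This operator is maximal accretive on $L^2(\rr^n)$, so it has a maximal accretive square root. If $A$ is self-adjoint, the spectral theorem gives
\begin{equation}\label{f: domain}
\Dom(\sqrt L)=W^{1,2},
\end{equation}
together with the homogeneous estimate
\begin{equation}\label{f: homogeneous}
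C^{-1}\norm{\nabla u}_2\leq \norm{\sqrt L\,u}_2\leq C\norm{\nabla u}_2 .
\end{equation}
The problem of removing self-adjointness goes back to Kato \cite{K1}. For operators defined by abstract sesquilinear forms this is impossible, as McIntosh \cite{Mc1} showed. For the differential operator $L$, however, \eqref{f: domain} and \eqref{f: homogeneous} are true. This was proved by Coifman, McIntosh and Meyer \cite{CMM} for $n=1$, and by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT} for all $n$.

Kato's motivation came from evolution equations with time dependent coefficients, and it leads to a second question, which concerns self-adjoint operators only (see \cite{Mc2}). If $A_t$ is self-adjoint and depends analytically on $t$ in the $L^\infty$ norm, how regular is the map
\begin{equation}\label{f: stability}
t\longmapsto \sqrt{-\dive A_t\nabla}\ \in\ \mathcal{L}(W^{1,2},L^2)\,?
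\end{equation}
On $\rr^n$ it is analytic, because \eqref{f: homogeneous} holds uniformly for complex values of $t$.

\smallskip
Both questions make sense on any complete Riemannian manifold $M$. Axelsson, Keith and McIntosh \cite{AKM} answered them affirmatively when $M$ is compact. They deduced that the spectral projections of the Hodge--Dirac operator depend in a Lipschitz way on $L^\infty$ changes of the metric. In the noncompact case, Morris \cite{Mo} proved \eqref{f: domain} on Euclidean submanifolds with bounded second fundamental form. Bandara and McIntosh \cite{BM} proved it, with Lipschitz dependence on the coefficients, when the Ricci tensor is bounded and the injectivity radius is positive; a related stability theorem for the spin Dirac operator is in \cite{BMR}. Auscher, Morris and Ros\'en \cite{AMR} then removed the upper bound on the Ricci tensor. In particular,
\begin{equation}\label{f: AMR}
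\operatorname{Ric}\geq -Kg\ \text{ and }\ r_{\mathrm{inj}}(M)>0\qquad\Longrightarrow\qquad \Dom(\sqrt L)=W^{1,2}(M).
\end{equation}
In answer to a question of McIntosh, Bandara \cite{B} showed that a positive injectivity radius is not necessary. Recently Brocchi and Ros\'en \cite{BR2} have treated a class of manifolds with thin cylindrical geometry.

These results leave open whether any geometric hypothesis is needed at all. To our knowledge, the literature contains no complete manifold on which \eqref{f: domain} or \eqref{f: homogeneous} fails, or on which the map \eqref{f: stability} is discontinuous. For a neighbouring problem completeness does suffice: by a recent theorem of Chen, Jiang, Li and Li \cite{CJLL}, the Riesz transform is bounded on $L^p$, $1<p\leq 2$, on every complete noncompact manifold.

\smallskip
In every dimension $n\geq 2$ we construct Cartan--Hadamard manifolds on which, respectively,
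\begin{enumerate}
\item both inclusions in \eqref{f: domain} fail for a real smooth $A$, arbitrarily close to the identity;
\item the geometry is bounded at every order, and both inequalities in \eqref{f: homogeneous} fail;
\item the map \eqref{f: stability} and the local Riesz transform are discontinuous along an analytic family of Laplace--Beltrami operators;
\item the geometry is bounded at every order, and the global Riesz transform is discontinuous along such a family.
\end{enumerate}
The injectivity radius is infinite in all cases, and in (1) and (3) the curvature can grow as slowly as desired. Thus the constant lower bound in \eqref{f: AMR} cannot be replaced by any bound that tends to $-\infty$.

\smallskip
Our starting point is the counterexample of Marini, Meda, Pigola and Veronelli to the $L^p$ gradient estimate \cite[Theorem~C]{MMPV}. They deform the plane conformally on a sequence of separated balls. A conformal change in dimension two preserves harmonic functions, so one can fix the test functions first and then choose the metric to distort their norms. They pass to higher dimensions by taking products, and slow down the curvature by spacing the balls. We borrow all of this scheme.

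Their argument needs $p>2$, because the Dirichlet integral is conformally invariant. Here that invariance is what we exploit: the conformal factor changes $\sqrt L$ while leaving the form of $L$ untouched. Suppose that $u_1,\dots,u_m$ are test functions on the plane, and that each $u_j$ solves $Lu_j=0$ near a compact set without holes that contains the supports of the previous ones. We find a conformal metric of nonpositive curvature in which $\norm{u_i}_2\norm{Lu_j}_2$ is negligible for all $i<j$. If the Kato estimate holds, the functions $\sqrt L\,u_j$ must then be almost orthogonal. We contradict this with the increments of the solution of a Dirichlet problem outside a moving slit.

Two classical families of coefficients provide these increments. For (1) and (2) we use the matrices with a jump in their skew part due to Kenig, Koch, Pipher and Toro \cite{KKPT}. For (3) and (4) we use the singular quasiconformal maps of Beurling and Ahlfors \cite{BA}, as Caffarelli, Fabes and Kenig \cite{CFK} did to produce singular elliptic measures. The use of widely separated spectral scales is already present in McIntosh's abstract example \cite{Mc1}. The mechanism behind (3) is akin to Larson's discovery that a similarity need not preserve the measure class of a continuous nest \cite{La}.

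\smallskip
Section~\ref{s: main} fixes the notation and states the theorems. Section~\ref{s: abstract} contains two operator theoretic lemmas, and Section~\ref{s: slit} describes the increments. In Section~\ref{s: conformal} we build the conformal metrics and assemble them into one manifold. Statements (1) and (2) are proved in Section~\ref{s: counterex}, and statements (3) and (4) in Section~\ref{s: metric}.

\section{Assumptions and main results}\label{s: main}

Manifolds are smooth, connected, complete and without boundary. A Cartan--Hadamard manifold is a simply connected one with $\sect\leq 0$. We write $r(x)$ for the distance of $x$ from a fixed origin. The norm and the inner product of $L^2$, for functions, vector fields or forms, are denoted by $\norm{\cdot}$ and $(\cdot,\cdot)$. For $\tau\in\{0,1\}$ we set
\[
E_\tau(u):=\big(\norm{\nabla u}^2+\tau\norm{u}^2\big)^{1/2},
\]
so that $E_1$ is the norm of $W^{1,2}(M)$. Endomorphisms are measured in the operator norm. A tensor field is \emph{bounded at every order} if it and each of its covariant derivatives are bounded.

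\begin{definition}
A \emph{coefficient field} on $(M,g)$ is a real measurable section $A$ of $\operatorname{End}(TM)$ such that $|A|\leq\Lambda$ and $g(A\xi,\xi)\geq\kappa|\xi|^2$, for some constants $0<\kappa\leq 1\leq\Lambda$. We denote by $L_A=-\dive A\nabla$ the maximal accretive operator on $L^2(M)$ associated with the form $(A\nabla u,\nabla v)$ on $W^{1,2}(M)$.
\end{definition}

From now on we fix an integer $n\geq 2$, a number $\varepsilon>0$ and a nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ that tends to infinity. All three are arbitrary. Our first result concerns the domain of the square root.

\begin{theoremA}\label{t: domain}
There exist an $n$ dimensional Cartan--Hadamard manifold $M$ with $\sect\geq-\omega(r)$ and a smooth coefficient field $A$, with $A-I$ skew-symmetric and $|A-I|\leq\varepsilon$, such that none of the three spaces
\[
\Dom\big(\sqrt{L_A}\big),\qquad \Dom\big(\sqrt{L_A^*}\big),\qquad W^{1,2}(M)
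\]
is contained in another.
\end{theoremA}

\begin{remark}
The operator in Theorem~\ref{t: domain} is $-\Delta+X$, where $X$ is a smooth divergence free vector field. When $n=2$, our field $A$ also tends to the identity at infinity.
\end{remark}

Under bounded geometry the three spaces coincide, by \eqref{f: AMR}. The homogeneous estimate may nonetheless fail.

\begin{theoremA}\label{t: homogeneous}
There exist an $n$ dimensional Cartan--Hadamard manifold $M$ and a smooth coefficient field $A$, with $A-I$ skew-symmetric and $|A-I|\leq\varepsilon$, such that $A$ and the curvature tensor are bounded at every order, and
\[
\inf_{0\neq u\in C_c^\infty(M)}\frac{\norm{\sqrt{L_A}\,u}}{\norm{\nabla u}}=0,
\qquad
\sup_{0\neq u\in C_c^\infty(M)}\frac{\norm{\sqrt{L_A}\,u}}{\norm{\nabla u}}=\infty .
\]
\end{theoremA}

We turn to self-adjoint operators. Let $(M,g)$ have infinite volume, and let $S$ be a smooth, symmetric, trace free section of $\operatorname{End}(TM)$ with $|S|\leq 1$. We call such an $S$ a \emph{deformation field}. It generates the analytic family of metrics
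\[
g_t:=g(e^{-tS}\cdot,\cdot),\qquad e^{-|t|}g\leq g_t\leq e^{|t|}g .
\]
They are complete and have the same Riemannian measure, and their Laplace--Beltrami operators are $\Delta_t=-L_{\exp(tS)}$. The Riesz transform $\R_\tau(t)=d(\tau-\Delta_t)^{-1/2}$ is the bounded operator from $L^2(M)$ to $L^2(M;T^*M)$ determined by
\[
\R_\tau(t)\sqrt{\tau-\Delta_t}\,u=du\qquad\forall u\in W^{1,2}(M).
\]
It is called local if $\tau=1$ and global if $\tau=0$. The norms below are those of $g=g_0$.

\begin{theoremA}\label{t: metric}
There exist an $n$ dimensional Cartan--Hadamard manifold with $\sect\geq-\omega(r)$ and a deformation field on it such that
\begin{equation}\label{f: jump root}
\limsup_{t\to0}\,\big\Vert\sqrt{\tau-\Delta_t}-\sqrt{\tau-\Delta_0}\big\Vert_{W^{1,2}\to L^2}\geq\sqrt2\qquad\text{for }\tau=0,1,
\end{equation}
and
\begin{equation}\label{f: jump Riesz}
\limsup_{t\to0}\,\norm{\R_1(t)-\R_1(0)}_{L^2\to L^2}\geq\sqrt2 .
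\end{equation}
\end{theoremA}

\begin{theoremA}\label{t: metric bg}
There exist an $n$ dimensional Cartan--Hadamard manifold and a deformation field $S$ on it such that $S$ and the curvature tensor are bounded at every order, and
\[
\limsup_{t\to0}\,\norm{\R_0(t)-\R_0(0)}_{L^2\to L^2}\geq\sqrt2 .
\]
\end{theoremA}

\begin{remark}
Let $D_t$ be the Hodge--Dirac operator of $g_t$. The restrictions of $D_t(1+D_t^2)^{-1/2}$ and $\operatorname{sgn}D_t$ to functions are $\R_1(t)$ and $\R_0(t)$. Hence $t\mapsto D_t$ is not Riesz continuous in Theorem~\ref{t: metric}, and $t\mapsto\operatorname{sgn}D_t$ is not norm continuous in Theorem~\ref{t: metric bg}.
\end{remark}

\section{Square roots and almost orthogonality}\label{s: abstract}

Let $L=L_A$ and $T=\tau+L$, with $\tau\in\{0,1\}$. We shall use the following standard facts; see \cite{K1} and \cite[Chapters V and VI]{K2}. One has $L^*=L_{A^*}$ and $(\sqrt T)^*=\sqrt{T^*}$. The domain of $\sqrt T$ does not depend on $\tau$, and $\sqrt{1+L}$ has a bounded inverse. Finally, $\Dom(L)$ is dense in $W^{1,2}(M)$ and is a core for $\sqrt T$.

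The first lemma is the duality argument of Lions \cite{Li} and Kato \cite{K1}, in the presence of a symmetry.

\begin{lemma}\label{l: duality}
Suppose that $M$ has infinite volume and admits an isometry $\iota$ with $d\iota\circ A=A^*\circ d\iota$. Assume that one of the inequalities
\[
\text{\rm(i)}\quad \norm{\sqrt T u}\leq C\,E_\tau(u),\qquad\qquad
\text{\rm(ii)}\quad E_\tau(u)\leq C\,\norm{\sqrt T u}
\]
holds for all $u\in\Dom(L)$. Then $\Dom(\sqrt L)=\Dom(\sqrt{L^*})=W^{1,2}(M)$, and for some $K\geq1$
\begin{equation}\label{f: two sided}
K^{-1}E_\tau(u)\leq\norm{\sqrt T u},\ \norm{\sqrt{T^*}u}\leq K\,E_\tau(u)\qquad\forall u\in W^{1,2}(M).
\end{equation}
The same conclusion holds, with $\tau=1$, if one of these three spaces is contained in another.
\end{lemma}

\begin{proof}
Composition with $\iota$ is unitary, preserves $E_\tau$ and intertwines $L$ and $L^*$. So each of (i) and (ii) holds for $T$ if and only if it holds for $T^*$.

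Assume (i). By density, $W^{1,2}(M)\subseteq\Dom(\sqrt{T^*})$ and $\norm{\sqrt{T^*}u}\leq CE_\tau(u)$ on $W^{1,2}(M)$. For $u\in\Dom(L)$ we have
\begin{equation}\label{f: coercive}
\kappa\,E_\tau(u)^2\leq\re(Tu,u)\leq\norm{\sqrt Tu}\,\norm{\sqrt{T^*}u},
\end{equation}
and (ii) follows. Conversely, assume (ii). For $u\in\Dom(L)$ and $v\in\Dom(L^*)$,
\[
|(\sqrt Tu,\sqrt{T^*}v)|=|(Tu,v)|\leq\Lambda\,E_\tau(u)E_\tau(v)\leq C\Lambda\,E_\tau(u)\,\norm{\sqrt{T^*}v}.
\]
Since the volume is infinite, $T$ is injective, so $T^*$ and $\sqrt{T^*}$ have dense range. By the core property the vectors $\sqrt{T^*}v$ above are dense in $L^2(M)$, and (i) follows.

Thus the graph norm of $\sqrt T$ is equivalent to $E_1$ on $\Dom(L)$, which is dense in both $\Dom(\sqrt T)$ and $W^{1,2}(M)$. The same applies to $T^*$. This proves the first assertion.

For the second, take $\tau=1$. By symmetry there are three inclusions to consider, and we apply the closed graph theorem to each. The inclusion $W^{1,2}(M)\subseteq\Dom(\sqrt L)$ gives (i), and the opposite one gives (ii). The inclusion $\Dom(\sqrt L)\subseteq\Dom(\sqrt{L^*})$ gives $\norm{\sqrt{T^*}u}\leq C\norm{\sqrt Tu}$, hence (ii) by \eqref{f: coercive}.
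\end{proof}

The second lemma bounds a nonlocal quantity by a local one.

\begin{lemma}\label{l: orthogonality}
Let $T_1$ and $T_2$ be maximal accretive. Suppose that $\Dom(\sqrt{T_2})\subseteq\Dom(\sqrt{T_1^*})$ and that $\norm{\sqrt{T_1^*}f}\leq C\norm{\sqrt{T_2}f}$ on $\Dom(\sqrt{T_2})$. Then
\[
|(\sqrt{T_1}\,u,\sqrt{T_2}\,v)|\leq C\,\norm{u}\,\norm{T_2v}\qquad\forall u\in\Dom(T_1),\quad\forall v\in\Dom(T_2).
\]
\end{lemma}

\begin{proof}
The function $f=\sqrt{T_2}\,v$ belongs to $\Dom(\sqrt{T_2})$, and $\sqrt{T_2}f=T_2v$. The inner product equals $(u,\sqrt{T_1^*}f)$.
\end{proof}

\section{Increments along a slit}\label{s: slit}

In this section the plane $\rr^2=\cc$, with variable $z=x+iy$, carries the Euclidean metric. We denote by $J$ the rotation by $\pi/2$, and by $\Gamma_s$ the ray $[s,\infty)$ of the real axis.

\begin{definition}
Let $A$ be a coefficient field on $\rr^2$ and let $s<t$. An \emph{$A$-increment over $[s,t]$} is a real continuous function $\psi\in W^{1,2}_{\mathrm{loc}}(\rr^2)$ such that
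\begin{itemize}
\item[a)] $\nabla\psi\in L^2$, $\psi=0$ on $\Gamma_t$, and $\psi(z)\to0$ as $z\to\infty$;
\item[b)] $\dive A\nabla\psi=0$ weakly in $\rr^2\setminus\Gamma_s$.
\end{itemize}
\end{definition}

\begin{remark}\label{r: approximation}
Condition a) implies that $\nabla\psi$ is an $L^2$ limit of gradients of functions in $C_c^\infty(\rr^2\setminus\Gamma_t)$. Indeed, for $\eta>0$ the function $(|\psi|-\eta)_+\operatorname{sgn}\psi$ has compact support in $\rr^2\setminus\Gamma_t$. Its gradient $1_{\{|\psi|>\eta\}}\nabla\psi$ tends to $\nabla\psi$ in $L^2$ as $\eta\to0$, and it remains to mollify.
\end{remark}

The coefficients in the next lemma are those of \cite{KKPT}. We let the slit run along their line of discontinuity.

\begin{lemma}\label{l: jump}
Let $k\geq0$, and set
\[
A=I+k\,(\operatorname{sgn}y)\,J,\qquad \alpha=\frac12+\frac1\pi\arctan k .
\]
There are $A$-increments $\psi_{s,t}$ over $[s,t]$, for all $s<t$, such that
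\begin{equation}\label{f: increments}
\psi_{s,t}+\psi_{t,t'}=\psi_{s,t'}\qquad\text{and}\qquad\norm{\nabla\psi_{s,t}}=(t-s)^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Let $p(z)=\im z^\alpha$ for $y\geq0$, with $0\leq\arg z\leq\pi$, and extend $p$ evenly in $y$. This function is continuous, homogeneous of degree $\alpha$ and locally in $W^{1,2}$, and it vanishes on $\Gamma_0$. In each open half-plane $p$ is harmonic and $A$ is constant with symmetric part $I$, so $\dive A\nabla p=0$ there.

The vertical component of $A\nabla p$ is $k(\operatorname{sgn}y)\,\partial_xp+\partial_yp$, which is odd in $y$. Its limit from above at a point $x<0$ is
\[
k\im(\alpha z^{\alpha-1})+\re(\alpha z^{\alpha-1})=-\alpha|x|^{\alpha-1}\big(k\sin\pi\alpha+\cos\pi\alpha\big)=0,
\]
because $\cot\pi\alpha=-k$. Hence $\dive A\nabla p=0$ weakly in $\rr^2\setminus\Gamma_0$.

Now set $\psi_{s,t}(z)=c\,\big(p(z-t)-p(z-s)\big)$, with $c>0$. This function vanishes on $\Gamma_t$ and satisfies b). By the mean value theorem in the horizontal direction, $\psi_{s,t}=O(|z|^{\alpha-1})$ and $\nabla\psi_{s,t}=O(|z|^{\alpha-2})$ at infinity. Since $\alpha<1$, condition a) holds. The first identity in \eqref{f: increments} is obvious. The second follows by translation and scaling, once $c$ is chosen so that $\norm{\nabla\psi_{0,1}}=1$.
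\end{proof}

For $k=0$ the energy $\norm{\nabla\psi_{s,t}}^2$ is the length of $[s,t]$. We next show that a small symmetric perturbation of the coefficients can replace length by a singular measure.

\begin{lemma}\label{l: singular}
There is a sequence $\eta_\ell\to0$ with the following property. For each integer $\ell\geq1$ there exist
\begin{itemize}
\item a measurable, symmetric, trace free matrix field $S$ on $\rr^2$ with $|S|\leq1$,
\item a partition $0=s_0<\dots<s_m=1$,
\item $I$-increments $\psi_j$ and $e^{S/\ell}$-increments $\psi_j'$ over $[s_{j-1},s_j]$, for $1\leq j\leq m$,
\end{itemize}
such that
\[
\Big\Vert\nabla\sum_j\psi_j\Big\Vert=1,\qquad
\Big\Vert\nabla\sum_j(\psi_j-\psi_j')\Big\Vert<\eta_\ell,\qquad
\sum_j\norm{\nabla\psi_j}\,\norm{\nabla\psi_j'}<\frac1\ell .
\]
\end{lemma}

\begin{proof}
Beurling and Ahlfors \cite{BA} proved that, for each $K>1$, there is a $K$-quasiconformal self-map of the upper half-plane whose boundary function is an increasing homeomorphism of $\rr$ with zero derivative almost everywhere. Take $K=e^{1/\ell}$, extend the map by reflection, and normalise it by a real affine map. We obtain a $K$-quasiconformal homeomorphism $f=f_\ell$ of $\cc$ that fixes $0$ and $1$, and whose restriction $h$ to $\rr$ is increasing and singular.

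The matrix $A_f=(\det Df)\,(Df^{\,T}Df)^{-1}$ is symmetric, with determinant one and eigenvalues in $[K^{-1},K]$. Thus $A_f=e^{S/\ell}$ with $S$ as in the statement. Composition with $f$ and with $f^{-1}$ preserves the class of continuous $W^{1,2}_{\mathrm{loc}}$ functions with gradient in $L^2$, and in this class
\begin{equation}\label{f: qc}
\big(A_f\nabla(v\circ f),\nabla(w\circ f)\big)=(\nabla v,\nabla w);
\end{equation}
see \cite[Chapter~3]{AIM}. In particular, $\norm{\nabla(v\circ f)}^2\leq K\norm{\nabla v}^2$.

Let $\psi_{s,t}$ be given by Lemma~\ref{l: jump} with $k=0$. For a partition of $[0,1]$ still to be chosen, set
\[
\psi_j=\psi_{s_{j-1},s_j},\qquad\psi_j'=\psi_{h(s_{j-1}),h(s_j)}\circ f .
\]
Since $f(\Gamma_s)=\Gamma_{h(s)}$, formula \eqref{f: qc} shows that $\psi_j'$ is an $A_f$-increment over $[s_{j-1},s_j]$. Moreover,
\[
\sum_j\norm{\nabla\psi_j}\,\norm{\nabla\psi_j'}\leq K^{1/2}\sum_j(s_j-s_{j-1})^{1/2}\big(h(s_j)-h(s_{j-1})\big)^{1/2}.
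\]
The measures $dh$ and $ds$ are mutually singular and have no atoms. So, given $\delta>0$, there is a finite union of intervals $F\subseteq[0,1]$ of length less than $\delta$ whose complement in $[0,1]$ has $dh$-measure less than $\delta$. Choose a partition that contains the endpoints of these intervals. The Cauchy--Schwarz inequality, applied separately inside and outside $F$, bounds the last sum by $2\sqrt\delta$. For small $\delta$ this gives the third assertion.

By \eqref{f: increments}, $\sum_j\psi_j=\psi_{0,1}$ and $\sum_j\psi_j'=\psi_{0,1}\circ f_\ell$, and the first assertion is clear. The maps $f_\ell$ fix $0$, $1$ and $\infty$, and their dilatations tend to one, so they converge locally uniformly to the identity \cite[Chapter~3]{AIM}. Hence $\psi_{0,1}\circ f_\ell\to\psi_{0,1}$ locally uniformly. We also have $\norm{\nabla(\psi_{0,1}\circ f_\ell)}^2\leq e^{1/\ell}\norm{\nabla\psi_{0,1}}^2$. It follows that the gradients converge weakly, and then strongly, in $L^2$. This is the second assertion.
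\end{proof}

\section{Conformal deformations of nonpositive curvature}\label{s: conformal}

Let $g=e^{2\Phi}|dz|^2$ on $\rr^2$, and let $A$ be a smooth matrix field, regarded as a section of $\operatorname{End}(T\rr^2)$. The form $(A\nabla u,\nabla v)$ does not depend on $\Phi$. Therefore, if $L_A^e$ denotes the Euclidean operator, then for $u\in C_c^\infty(\rr^2)$
\begin{equation}\label{f: conformal}
\norm{u}^2=\int|u|^2e^{2\Phi}\,dx\,dy,\qquad\norm{L_Au}^2=\int|L_A^eu|^2e^{-2\Phi}\,dx\,dy .
\end{equation}
The curvature of $g$ is nonpositive exactly when $\Phi$ is subharmonic. To produce subharmonic functions we use Hilbert's lemniscate theorem \cite[Theorem~5.5.8]{R}: if $H\subseteq\cc$ is compact with connected complement and $U$ is a neighbourhood of $H$, then there is a polynomial $q$ such that $|q|>\max_H|q|$ outside $U$.

By a \emph{smoothing} of a coefficient field $A$ on $\rr^2$ we mean a sequence of smooth coefficient fields, with common constants $\kappa$ and $\Lambda$, that converges to $A$ almost everywhere, each term being equal to $I$ outside a compact set.

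The following proposition is the main step. We state it for two coefficient fields at once, as needed in Section~\ref{s: metric}.

\begin{proposition}\label{p: block}
Let $s_0<\dots<s_m$ and $\delta>0$. For $\nu=1,2$, let $A^\nu$ be a coefficient field on $\rr^2$ with a smoothing $\{A_N^\nu\}$, and let $\psi_j^\nu$ be an $A^\nu$-increment over $[s_{j-1},s_j]$, $1\leq j\leq m$. Then there exist an index $N$, real functions $u_j^\nu\in C_c^\infty(\rr^2)$ and a conformal Cartan--Hadamard metric on $\rr^2$, flat outside a compact set, such that in this metric
\begin{itemize}
\item[a)] $\norm{\nabla(u_j^\nu-\psi_j^\nu)}<\delta$ for all $j$ and $\nu$;
\item[b)] $\norm{u_i^{\nu'}}\,\norm{L_{A_N^\nu}u_j^\nu}<\delta$ for all $i<j$ and all $\nu,\nu'$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the test functions.} Condition a) is conformally invariant, so in this step we use the Euclidean metric. Fix $\eta>0$. By Remark~\ref{r: approximation} and dominated convergence, there are $\varphi_j^\nu\in C_c^\infty(\rr^2\setminus\Gamma_{s_j})$ and $N$ such that
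\begin{equation}\label{f: eta}
\norm{\nabla(\varphi_j^\nu-\psi_j^\nu)}<\eta,\qquad\norm{(A_N^\nu-A^\nu)\nabla\psi_j^\nu}<\eta\qquad\forall j,\nu .
\end{equation}
For $R>1$, the compact set
\[
H(s,R)=\{z:\ |z-s|\leq R,\ \dist(z,\Gamma_s)\geq1/R\}
\]
has connected complement. As $R\to\infty$, the interiors of these sets exhaust $\rr^2\setminus\Gamma_s$. The rays $\Gamma_{s_j}$ decrease with $j$. So, starting from $H_0=\emptyset$, we can choose $H_j=H(s_j,R_j)$ with
\[
H_{j-1}\cup\supp\varphi_j^1\cup\supp\varphi_j^2\subseteq\inte H_j,\qquad 1\leq j\leq m.
\]
We claim that there are $u_j^\nu\in C_c^\infty(\rr^2)$ such that
\begin{equation}\label{f: supports}
\supp u_j^\nu\subseteq H_j,\qquad L^e_{A_N^\nu}u_j^\nu=0\ \text{ near }H_{j-1},\qquad\norm{\nabla(u_j^\nu-\psi_j^\nu)}\leq C\eta,
\end{equation}
where $C$ depends only on $\kappa$ and $\Lambda$.

For $j=1$ take $u_1^\nu=\varphi_1^\nu$. Let $j\geq2$, and drop the index $\nu$. Choose an open set $\Omega$ with
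\[
H_{j-1}\subseteq\Omega\Subset(\inte H_j)\setminus\Gamma_{s_{j-1}} .
\]
By the Lax--Milgram lemma there is $w\in W_0^{1,2}(\Omega)$ such that
\[
(A_N\nabla w,\nabla\chi)=(A_N\nabla\varphi_j,\nabla\chi)=(A_N\nabla\varphi_j-A\nabla\psi_j,\nabla\chi)\qquad\forall\chi\in W_0^{1,2}(\Omega).
\]
The second equality holds because $\dive A\nabla\psi_j=0$ in $\Omega$. Taking $\chi=w$ and using \eqref{f: eta}, we get $\norm{\nabla w}\leq\kappa^{-1}(\Lambda+1)\eta$.

Extend $w$ by zero. The function $v=\varphi_j-w$ is in $W^{1,2}(\rr^2)$ and has compact support in $\inte H_j$. It solves $\dive A_N\nabla v=0$ in $\Omega$, so it is smooth there. Pick $\chi\in C_c^\infty(\Omega)$ equal to one near $H_{j-1}$, and let $u_j$ be the sum of $\chi v$ and a mollification of $(1-\chi)v$. If the radius of the mollifier is small, then $u_j$ is supported in $H_j$, coincides with $v$ near $H_{j-1}$, and satisfies $\norm{\nabla(u_j-v)}<\eta$. This proves \eqref{f: supports}. We take $\eta$ so small that a) holds.

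\smallskip
\emph{Step 2: the metric.} Let $\theta:\rr\to[0,\infty)$ be a smooth convex function that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$ and is affine on $[1,\infty)$. For $1\leq j<m$, the compact set
\[
Z_j=\bigcup_\nu\supp L^e_{A_N^\nu}u_{j+1}^\nu
\]
does not meet $H_j$, by \eqref{f: supports}. Hilbert's theorem gives a nonconstant polynomial $q_j$ with $|q_j|\leq1$ on $H_j$ and $|q_j|>1$ on $Z_j$. Set $\Phi_j=\theta(\log|q_j|)$, understood as zero at the zeros of $q_j$. This function is smooth, nonnegative and subharmonic, and it is harmonic outside the compact set $\{|q_j|\leq e\}$. It vanishes on $H_j$, and it is bounded below on $Z_j$ by some $\gamma_j>0$.

For positive constants $c_1,\dots,c_{m-1}$, consider
\[
\Phi=\sum_{j=1}^{m-1}c_j\Phi_j,\qquad g=e^{2\Phi}|dz|^2 .
\]
The metric $g$ is complete because $\Phi\geq0$. Its curvature is nonpositive and compactly supported.

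The functions $\Phi_j,\dots,\Phi_{m-1}$ all vanish on $H_j$. Hence, by \eqref{f: conformal} and \eqref{f: supports}, the norms $\norm{u_i^{\nu'}}$ with $i\leq j$ depend only on $c_1,\dots,c_{j-1}$. On the other hand, whatever the other constants are,
\[
\norm{L_{A_N^\nu}u_{j+1}^\nu}^2\leq e^{-2c_j\gamma_j}\int|L^e_{A_N^\nu}u_{j+1}^\nu|^2\,dx\,dy .
\]
We obtain b) by choosing $c_1,c_2,\dots,c_{m-1}$ large enough, in this order.
\end{proof}

Next, we place a sequence of such surfaces inside a single one, keeping the sign of the curvature.

\begin{lemma}\label{l: gluing}
For $\ell\geq1$, let $X_\ell$ be an oriented Cartan--Hadamard surface that is flat outside a geodesic ball $B_\ell$, and let $d_\ell>0$. There exist an oriented Cartan--Hadamard surface $\Sigma$, a point $o\in\Sigma$ and an orientation reversing isometric involution $\iota$ fixing $o$, with the following properties.
\begin{itemize}
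\item[a)] $\Sigma$ contains a copy of each oriented Riemannian manifold $B_\ell$, at distance at least $d_\ell$ from $o$.
\item[b)] The sets $B_\ell$ and $\iota(B_\ell)$, $\ell\geq1$, form a disjoint and locally finite family, and $\Sigma$ is flat outside their union.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R_\ell$ be the radius of $B_\ell$. Take positively oriented Fermi coordinates along a geodesic line, with origin at the centre of $B_\ell$. On a Cartan--Hadamard surface they are global, and the metric reads $G_\ell(x,y)^2dx^2+dy^2$, where
\[
\partial_y^2G_\ell=-\sect\cdot\,G_\ell,\qquad G_\ell(x,0)=1,\qquad\partial_yG_\ell(x,0)=0 .
\]
In particular $G_\ell\geq1$. So the coordinate $x$ is $1$-Lipschitz, and $B_\ell\subseteq\{|x|<R_\ell\}$. The curvature thus vanishes for $|x|\geq R_\ell$, and the differential equation gives $G_\ell=1$ there.

Choose $x_\ell$ so that the intervals $[x_\ell-R_\ell,x_\ell+R_\ell]$ are pairwise disjoint and $x_\ell-R_\ell\geq d_\ell+\ell$. Set $G(x,y)=G_\ell(|x|-x_\ell,y)$ when $|x|$ is in the $\ell$-th interval, and $G=1$ elsewhere. The metric $G^2dx^2+dy^2$ on $\rr^2$ is smooth and nonpositively curved, and it is complete because $G\geq1$. It has the required properties, with $o=(0,0)$ and $\iota(x,y)=(-x,y)$.
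\end{proof}

We record how the relevant norms behave under two further operations.

\begin{remark}[Scaling]\label{r: scaling}
If the metric of a surface is multiplied by a constant $\rho^2$, then $\norm{\nabla u}$ is unchanged, $\norm{u}$ is multiplied by $\rho$, and $\norm{L_Av}$ is divided by $\rho$. Hence, for test functions $u$ and $v$, the quantities
\begin{equation}\label{f: quantities}
E_\tau(u)\qquad\text{and}\qquad\norm{u}\,\norm{(\tau+L_A)v}
\end{equation}
do not depend on $\rho$ when $\tau=0$. As $\rho\to0$, their values for $\tau=1$ tend to their values for $\tau=0$. The $i$-th covariant derivatives of the curvature and of an endomorphism field have their norms multiplied by $\rho^{-2-i}$ and $\rho^{-i}$, respectively.
\end{remark}

\begin{remark}[Products]\label{r: products}
Let $M=\Sigma\times\rr^{n-2}$, with $n\geq3$, and extend a smooth field $A$ on $\Sigma$ as $A\oplus I$. If $\zeta\in C_c^\infty(\rr^{n-2})$ and $\norm{\zeta}=1$, then $\norm{u\otimes\zeta}=\norm u$ and
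\[
\norm{\nabla(u\otimes\zeta)}^2=\norm{\nabla u}^2+\norm u^2\norm{\nabla\zeta}^2,\qquad
L_{A\oplus I}(u\otimes\zeta)=(L_Au)\otimes\zeta-u\otimes\Delta\zeta .
\]
By dilating $\zeta$ we make $\norm{\nabla\zeta}$ and $\norm{\Delta\zeta}$ as small as we wish. Hence any finite set of strict inequalities between continuous functions of quantities of type \eqref{f: quantities} passes from $\Sigma$ to $M$.
\end{remark}

\section{Counterexamples to the square root estimates}\label{s: counterex}

The two theorems are proved together, as they differ only in the scale given to the surfaces $X_\ell$.

\begin{proof}[Proof (of Theorems~\ref{t: domain} and \ref{t: homogeneous})]
Fix $\ell\geq1$ and apply Lemma~\ref{l: jump} with $k=\varepsilon/\ell$. Since $\alpha>1/2$, we can choose $m$ with $m^{1-2\alpha}<1/\ell$. The increments $\psi_j=\psi_{(j-1)/m,\,j/m}$ satisfy
\[
\Big\Vert\nabla\sum_{j=1}^m\psi_j\Big\Vert=1,\qquad\sum_{j=1}^m\norm{\nabla\psi_j}^2=m^{1-2\alpha}<\frac1\ell .
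\]
The field $I+k(\operatorname{sgn}y)J$ has a smoothing $I+b_NJ$, with $b_N\in C_c^\infty(\rr^2)$ and $|b_N|\leq k$. We apply Proposition~\ref{p: block} with the same data for $\nu=1,2$, and with $\delta$ small. We obtain a Cartan--Hadamard surface $X_\ell$, a test function $b_\ell$ with $|b_\ell|\leq\varepsilon/\ell$, and test functions $u_1,\dots,u_m$ such that
\begin{equation}\label{f: test}
E_\tau\Big(\sum_ju_j\Big)^2>\frac12,\qquad
\sum_jE_\tau(u_j)^2+2\sum_{i<j}\norm{u_i}\,\norm{(\tau+L)u_j}<\frac1\ell
\end{equation}
for $\tau=0$. Here $L$ is the operator with coefficients $I+b_\ell J$. By conformality, $J$ is the rotation by $\pi/2$ of $X_\ell$.

We now rescale $X_\ell$, using Remark~\ref{r: scaling}.
\begin{itemize}
\item For Theorem~\ref{t: domain}, we take $\rho$ so small that \eqref{f: test} also holds for $\tau=1$, and we set $\tau=1$ in what follows.
\item For Theorem~\ref{t: homogeneous}, we take $\rho$ so large that the curvature, and the covariant derivatives of orders $1,\dots,\ell$ of the curvature and of $b_\ell$, are bounded by one. We set $\tau=0$ in what follows.
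\end{itemize}
Let $B_\ell$ be a ball of $X_\ell$ containing the supports of the curvature, of $b_\ell$ and of the $u_j$. Choose $d_\ell$ so that $\omega(d_\ell)\geq\max_{X_\ell}|\sect|$, and let $\Sigma$ be given by Lemma~\ref{l: gluing}. Define $b$ to be $b_\ell$ on $B_\ell$, $b_\ell\circ\iota$ on $\iota(B_\ell)$, and zero elsewhere. Set $A=I+bJ$, where $J$ is the rotation by $\pi/2$ of $\Sigma$. Since $\iota$ preserves $b$ and reverses the orientation,
\[
d\iota\circ A=(I-bJ)\circ d\iota=A^*\circ d\iota .
\]

Finally, let $M=\Sigma\times\rr^{n-2}$, and extend $A$ and $\iota$ by the identity of the second factor. Then $M$ is a Cartan--Hadamard manifold with $\sect\geq-\omega(r)$, and $A-I$ is skew-symmetric and bounded by $\varepsilon$. In the case of Theorem~\ref{t: homogeneous}, the curvature and $A$ are bounded at every order, because $J$ is parallel. The inequalities \eqref{f: test} involve only the metric and the coefficients on $B_\ell$. So, by Remark~\ref{r: products}, for every $\ell$ there are functions $u_j\in C_c^\infty(M)$ that satisfy them with $L=L_A$.

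\smallskip
We claim that \eqref{f: two sided} is false for $T=\tau+L_A$. Otherwise Lemma~\ref{l: orthogonality} applies with $T_1=T_2=T$ and $C=K^2$, and \eqref{f: test} yields
\begin{align*}
\frac1{2K^2}\leq\Big\Vert\sum_j\sqrt T\,u_j\Big\Vert^2
&\leq\sum_j\norm{\sqrt T\,u_j}^2+2\sum_{i<j}|(\sqrt T\,u_i,\sqrt T\,u_j)|\\
&\leq K^2\Big(\sum_jE_\tau(u_j)^2+2\sum_{i<j}\norm{u_i}\,\norm{Tu_j}\Big)\leq\frac{K^2}\ell .
\end{align*}
This is absurd for large $\ell$, and the claim is proved.

Theorem~\ref{t: domain} now follows from the last assertion of Lemma~\ref{l: duality}. In the case of Theorem~\ref{t: homogeneous}, $\sqrt{L_A}$ is bounded from $W^{1,2}(M)$ to $L^2(M)$, by \eqref{f: AMR} and the closed graph theorem. If either inequality in \eqref{f: homogeneous} held on $C_c^\infty(M)$, it would extend by density to $W^{1,2}(M)$, which contains $\Dom(L_A)$. Lemma~\ref{l: duality} would then give \eqref{f: two sided} with $\tau=0$, contradicting the claim.
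\end{proof}

\begin{remark}
If the sign of the curvature is of no concern, the example can be given the same shape as the one in \cite{MMPV}. Move the supports of $b_\ell$ and of the $u_j$, by a Euclidean similarity, into the disc of radius $1/8$ centred at $(\ell,0)$. For small $\rho$ the transported conformal factor is at most one on the concentric disc of radius $1/4$. Interpolate it to the constant one within that disc, and reflect across the vertical axis. This gives a complete metric $\lambda^2|dz|^2$, with $0<\lambda\leq1$, to which the argument above applies for both values of $\tau$.

Brocchi and Ros\'en \cite{BR1} ask for which weights $\mu$ and matrix weights $W$ the Kato estimate holds between $L^2(\mu)$ and $L^2(W)$. We see that on $\rr^2$ it can fail with $W=I$ and $\mu=\lambda^2$ smooth, positive and bounded.
\end{remark}

\section{Discontinuous dependence on the metric}\label{s: metric}

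For self-adjoint operators the hypothesis of Lemma~\ref{l: orthogonality} holds automatically. We use the lemma to show that the square roots of two nearby Laplacians send the same function to almost orthogonal vectors.

\begin{proof}[Proof (of Theorems~\ref{t: metric} and \ref{t: metric bg})]
Fix $\ell\geq1$ and take the data of Lemma~\ref{l: singular}. By truncating and mollifying $S$ we get a smoothing $e^{S_N/\ell}$ of $e^{S/\ell}$, where $S_N$ is smooth, compactly supported, symmetric and trace free, with $|S_N|\leq1$. We apply Proposition~\ref{p: block} to $A^1=I$, with the constant smoothing, and to $A^2=e^{S/\ell}$. This gives a Cartan--Hadamard surface $X_\ell$, a compactly supported deformation field $S_\ell$ on it, and test functions $u_j=u_j^1$ and $v_j=u_j^2$. Write
\[
u=\sum_ju_j,\qquad v=\sum_jv_j,\qquad T=\tau-\Delta_0,\qquad T'=\tau-\Delta_{1/\ell},
\]
and
\[
Q_\tau=\sum_jE_\tau(u_j)E_\tau(v_j)+\sum_{i<j}\Big(\norm{u_i}\,\norm{T'v_j}+\norm{v_i}\,\norm{Tu_j}\Big).
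\]
If $\delta$ is small enough, then for $\tau=0$
\begin{equation}\label{f: test II}
|E_\tau(u)-1|<\frac1\ell,\qquad E_\tau(u-v)<\eta_\ell,\qquad Q_\tau<\frac1\ell .
\end{equation}

For Theorem~\ref{t: metric} we shrink $X_\ell$ until \eqref{f: test II} also holds for $\tau=1$. For Theorem~\ref{t: metric bg} we enlarge it until the curvature, and the covariant derivatives of orders $1,\dots,\ell$ of the curvature and of $S_\ell$, are bounded by one. We then form $\Sigma$ and $M=\Sigma\times\rr^{n-2}$ as in Section~\ref{s: counterex}, with balls $B_\ell$ that contain all the supports involved. From now on $S$ denotes the field equal to $S_\ell\oplus0$ on $B_\ell\times\rr^{n-2}$ and to zero elsewhere. It is a deformation field, and $M$ and $S$ satisfy the geometric requirements of the two theorems. By Remark~\ref{r: products}, for every $\ell$ there are test functions on $M$ that satisfy \eqref{f: test II}. They do so for $\tau=0$ and $\tau=1$ simultaneously in the case of Theorem~\ref{t: metric}, and for $\tau=0$ in the case of Theorem~\ref{t: metric bg}.

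\smallskip
Let $\tau$ be one of these values. All limits below are taken as $\ell\to\infty$; recall that $u$, $v$ and $T'$ depend on $\ell$. The operators $T$ and $T'$ are self-adjoint, their square roots have domain $W^{1,2}(M)$, and
\begin{equation}\label{f: comparable}
\norm{\sqrt Tf}=E_\tau(f),\qquad e^{-1/(2\ell)}E_\tau(f)\leq\norm{\sqrt{T'}f}\leq e^{1/(2\ell)}E_\tau(f).
\end{equation}
So Lemma~\ref{l: orthogonality} applies to the pair $T$, $T'$ in either order, with $C=2$. Expand $(\sqrt Tu,\sqrt{T'}v)$ as a double sum. We use the Cauchy--Schwarz inequality on the diagonal and Lemma~\ref{l: orthogonality} off the diagonal, and obtain
\[
|(\sqrt Tu,\sqrt{T'}v)|\leq2Q_\tau\longrightarrow0 .
\]
By \eqref{f: test II} and \eqref{f: comparable}, $\norm{\sqrt{T'}(u-v)}\to0$, while $\norm{\sqrt Tu}$ and $\norm{\sqrt{T'}u}$ tend to one. Consequently
\begin{equation}\label{f: sqrt2}
\norm{\sqrt{T'}u-\sqrt Tu}\longrightarrow\sqrt2 .
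\end{equation}
In the case of Theorem~\ref{t: metric} we have $E_1(u)\to1$, and \eqref{f: jump root} follows.

\smallskip
It remains to deal with the Riesz transforms. Set $F=\sqrt{T'}u$, so that $\norm F\to1$. Since $\R_\tau(1/\ell)F=du=\R_\tau(0)\sqrt Tu$,
\begin{equation}\label{f: difference}
\big(\R_\tau(1/\ell)-\R_\tau(0)\big)F=\R_\tau(0)\big(\sqrt Tu-\sqrt{T'}u\big).
\end{equation}
The operator $\R_0(0)$ is an isometry, so \eqref{f: sqrt2} and \eqref{f: difference} prove Theorem~\ref{t: metric bg}.

For $\tau=1$ the right hand side of \eqref{f: difference} is $dw$, where $w=u-T^{-1/2}\sqrt{T'}u$. By \eqref{f: sqrt2},
\[
\norm{dw}^2+\norm w^2=\norm{\sqrt Tw}^2\longrightarrow2 .
\]
By \eqref{f: comparable}, the operator $\sqrt{T'}\,T^{-1/2}$ has norm at most $2$ on $L^2(M)$, and its adjoint extends $T^{-1/2}\sqrt{T'}$. Hence $\norm w\leq3\norm u$. Moreover $\norm u^2=E_1(u)^2-E_0(u)^2\to0$. Therefore $\norm{dw}\to\sqrt2$, which proves \eqref{f: jump Riesz}.
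\end{proof}

\begin{thebibliography}{AHLMT}

\bibitem[AIM]{AIM} K.~Astala, T.~Iwaniec and G.~Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[AHLMT]{AHLMT} P.~Auscher, S.~Hofmann, M.~Lacey, A.~McIntosh and Ph.~Tchamitchian, The solution of the Kato square root problem for second order elliptic operators on $\rr^n$, \emph{Ann. of Math.} \textbf{156} (2002), 633--654.

\bibitem[AMR]{AMR} P.~Auscher, A.~J.~Morris and A.~Ros\'en, Quadratic estimates for degenerate elliptic systems on manifolds with lower Ricci curvature bounds and boundary value problems, arXiv:2209.11529.

\bibitem[AKM]{AKM} A.~Axelsson, S.~Keith and A.~McIntosh, Quadratic estimates and functional calculi of perturbed Dirac operators, \emph{Invent. Math.} \textbf{163} (2006), 455--497.

\bibitem[B]{B} L.~Bandara, Rough metrics on manifolds and quadratic estimates, \emph{Math. Z.} \textbf{283} (2016), 1245--1281.

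\bibitem[BM]{BM} L.~Bandara and A.~McIntosh, The Kato square root problem on vector bundles with generalised bounded geometry, \emph{J. Geom. Anal.} \textbf{26} (2016), 428--462.

\bibitem[BMR]{BMR} L.~Bandara, A.~McIntosh and A.~Ros\'en, Riesz continuity of the Atiyah--Singer Dirac operator under perturbations of the metric, \emph{Math. Ann.} \textbf{370} (2018), 863--915.

\bibitem[BA]{BA} A.~Beurling and L.~Ahlfors, The boundary correspondence under quasiconformal mappings, \emph{Acta Math.} \textbf{96} (1956), 125--142.

\bibitem[BR1]{BR1} G.~Brocchi and A.~Ros\'en, The metric for matrix degenerate Kato square root operators, arXiv:2404.09580.

\bibitem[BR2]{BR2} G.~Brocchi and A.~Ros\'en, Global quadratic estimates for degenerate elliptic operators on cylinders, arXiv:2607.14902.

\bibitem[CFK]{CFK} L.~Caffarelli, E.~Fabes and C.~Kenig, Completely singular elliptic-harmonic measures, \emph{Indiana Univ. Math. J.} \textbf{30} (1981), 917--924.

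\bibitem[CJLL]{CJLL} R.~Chen, R.~Jiang, B.~Li and H.-Q.~Li, The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds, arXiv:2609.23503.

\bibitem[CMM]{CMM} R.~Coifman, A.~McIntosh and Y.~Meyer, L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes, \emph{Ann. of Math.} \textbf{116} (1982), 361--387.

\bibitem[K1]{K1} T.~Kato, Fractional powers of dissipative operators, \emph{J. Math. Soc. Japan} \textbf{13} (1961), 246--274; II, \emph{ibid.} \textbf{14} (1962), 242--248.

\bibitem[K2]{K2} T.~Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem[KKPT]{KKPT} C.~Kenig, H.~Koch, J.~Pipher and T.~Toro, A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations, \emph{Adv. Math.} \textbf{153} (2000), 231--298.

\bibitem[La]{La} D.~R.~Larson, Nest algebras and similarity transformations, \emph{Ann. of Math.} \textbf{121} (1985), 409--427.

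\bibitem[Li]{Li} J.-L.~Lions, Espaces d'interpolation et domaines de puissances fractionnaires d'op\'erateurs, \emph{J. Math. Soc. Japan} \textbf{14} (1962), 233--241.

\bibitem[MMPV]{MMPV} L.~Marini, S.~Meda, S.~Pigola and G.~Veronelli, $L^p$ gradient estimates and Calder\'on--Zygmund inequalities under Ricci lower bounds, arXiv preprint, July 2022.

\bibitem[Mc1]{Mc1} A.~McIntosh, On the comparability of $A^{1/2}$ and $A^{*1/2}$, \emph{Proc. Amer. Math. Soc.} \textbf{32} (1972), 430--434.

\bibitem[Mc2]{Mc2} A.~McIntosh, The square root problem for elliptic operators: a survey, in \emph{Functional-analytic methods for partial differential equations}, Lecture Notes in Math. 1450, Springer, 1990, 122--140.

\bibitem[Mo]{Mo} A.~J.~Morris, The Kato square root problem on submanifolds, \emph{J. Lond. Math. Soc.} \textbf{86} (2012), 879--910.

\bibitem[R]{R} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

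\end{thebibliography}

\end{document}
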